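# Moduli spaces of extremal Kähler metrics with $L^2$ norm curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study extremal Kähler metrics in every dimension and in arbitrary Kähler classes, assuming bounds on the volume, the Sobolev constant and the $L^2$ norm of the scalar curvature. Under one cohomological condition, every sequence of such metrics subconverges smoothly outside a closed set of real codimension at least four. The condition holds for every bounded set of Kähler classes on a fixed manifold, and it cannot be omitted in general. This answers a question of Chen and Weber. The underlying volume estimate uses only a bound on the scalar curvature.

**Contents.** 1. Introduction. 2. Kähler preliminaries. 3. Analytic lemmas. 4. Regularity of the metric. 5. Weak compactness.

## 1 Introduction

Extremal metrics are the critical points of Calabi's energy $\int R^2$ in a Kähler class. Kähler–Einstein metrics and constant scalar curvature Kähler (cscK) metrics are examples. Chen and Weber [CW] proved that extremal metrics in real dimension $n$ degenerate only to orbifolds, provided that the volume, the diameter, the Sobolev constant and $\int|\mathrm{Rm}|^{n/2}$ are controlled.

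For $n>4$ the last assumption is severe, since it forces the singularities to be isolated quotient singularities. The norm that cohomology controls is $\int|\mathrm{Rm}|^2$. The last problem of [CW, §2.6] asks what remains of the compactness theorem under an $L^2$ bound.

Let $(X,\omega)$ be a compact connected Kähler manifold of complex dimension $m\ge2$. Put $n=2m$ and $K=-2\pi c_1(X)$. We write $(X,\omega)\in\mathcal M(m,\Lambda)$ if

* *i*) the scalar curvature satisfies $|R|\le\Lambda$;
* *ii*) $\mathrm{Vol}\,X\le\Lambda$;
* *iii*) $\|f\|^2_{L^{2n/(n-2)}}\le\Lambda\int(|\nabla f|^2+f^2)$ for all Lipschitz functions $f$;
* *iv*) there is a nef class $\alpha$ such that $\alpha+K$ is nef and $\alpha\cdot[\omega]^{m-1}\le\Lambda$.

For extremal metrics, (*i*) follows from (*iii*) and a bound on $\int R^2$ (Proposition 2.1).

Let $r_\omega(x)$ be the largest scale at which $\omega$ is $C^1$ close to Euclidean in holomorphic coordinates at $x$; see §2.1. Put $\Sigma_r=\{r_\omega<r\}$. Our main estimate is the following.

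**Theorem 1.1** (cf. Theorem 5.3). *For every $\delta>0$ there is $C=C(m,\Lambda,\delta)$ such that every member of $\mathcal M(m,\Lambda)$ satisfies*
$$\mathrm{Vol}(\Sigma_r)\le C\,r^{4-\delta},\qquad 0<r\le1 .$$

**Theorem 1.2** (Compactness; cf. Theorem 5.4). *Let $(X_i,\omega_i)$ be extremal Kähler manifolds of dimension $m$ that satisfy (ii)–(iv) and $\int R^2\le\Lambda$. Then a subsequence converges in the Gromov–Hausdorff topology to a compact space $X_\infty$. Outside a closed set of Minkowski dimension at most $n-4$, the limit is a smooth extremal Kähler manifold and the convergence is smooth. No volume is lost.*

**Corollary 1.3.** *In each of the following cases, bounds on the volume, the Sobolev constant and $\int R^2$ suffice for the conclusion of Theorem 1.2.*

1. *The complex manifold is fixed, and the classes $[\omega_i]$ are bounded.*
2. *Each $X_i$ has nef canonical bundle or nef anticanonical bundle.*
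3. *The classes $[\omega_i]/2\pi$ are integral.*

In the first two cases the manifolds need not be projective. The classes may be irrational, and they may approach the boundary of the Kähler cone. Codimension four is optimal, as the product of a torus with a degenerating Kummer surface shows. If $m\ge3$ and (*iv*) is dropped, the convergence can fail to be smooth at every point (Example 2.3).

For $m=2$, orbifold compactness is due to Tian–Viaclovsky [TV], Anderson [An] and Chen–Weber [CW]. Zhang and Zhou [ZZ1], [ZZ2] have recently added algebraic convergence and a conical theory for polarized cscK surfaces. In higher dimensions, codimension four regularity for Kähler–Einstein metrics is due to Cheeger–Colding–Tian [CCT]. The corresponding volume estimates are due to Cheeger–Naber [CN] and Chen–Donaldson [CD]. Tian and Wang [TW] treated almost Einstein metrics. These higher dimensional results rest on a lower Ricci bound and its monotonicity formula, and we have neither. The estimates of Chen and Cheng [ChC] need no Ricci bound, but they assume an entropy bound relative to a fixed metric, which rules out degeneration.

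The proof has three parts.

First, for each scale $r$ we build a Kähler metric $\eta$ with $\mathrm{Ric}(\eta)\ge-r^{-2}\eta$ that is close to $\omega$ outside a set of volume about $r^4$. It solves a twisted form of the continuity equation of La Nave and Tian [LT]. The exponent $4$ appears because the scalar curvature accounts exactly for the first variation of the intersection numbers. Here we use Tosatti's transcendental Morse inequality [To].

Second, we prove that $\omega$ is regular wherever $\eta$ is almost Euclidean and close to $\omega$ in measure. This is the main difficulty, because closeness in measure allows $\omega$ to degenerate along very thin tubes. We exclude such tubes by a perturbation theorem for the scalar curvature equation. It requires only an $L^{11/10}$ bound on the inverse metric, and this bound may be polynomially large.

Third, we derive that polynomial bound from the very quantity we want to estimate, $Q=\sup_s s^{-3}\mathrm{Vol}(\Sigma_s)$. A covering argument then gives $Q\le C(1+Q^{3/4})$.

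**Organization.** Section 2 fixes notation, states the results we quote and discusses the hypotheses. Section 3 contains the local analysis. In Section 4 we construct $\eta$ and prove the $\epsilon$-regularity theorem. Section 5 proves Theorems 1.1 and 1.2.

## 2 Kähler preliminaries

### 2.1 Notation

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=\mathrm{tr}_\omega dd^c$, $R=\mathrm{tr}_\omega\mathrm{Ric}(\omega)$ and $dV=\omega^m/m!$. Gradients are normalized by $\int|\nabla f|^2=-\int f\Delta f$. "Psh" means plurisubharmonic.

On $\mathbb C^m$ let $\beta=dd^c|z|^2$, $d\lambda=\beta^m/m!$ and $B_s=\{|z|<s\}$. Lengths are normalized so that $\beta$ gives the usual distance. In a chart we put
$$G=\log(\omega^m/\beta^m),\qquad w=\mathrm{tr}_\omega\beta .$$
If $\omega=dd^c\varphi$, then
$$dd^cG=-\mathrm{Ric}(\omega),\qquad \Delta G=-R,\qquad \Delta(\partial_j\varphi)=\partial_jG. \tag{2.1}$$

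A *regular chart* of radius $s$ at $x$ is a holomorphic embedding $F:B_s\to X$ with $F(0)=x$, such that the matrix $g$ of $F^*\omega$ satisfies $g(0)=I$ and $|Dg|\le1/(2s)$. We let $r_\omega(x)$ be the supremum of the radii $s\le1$ of such charts. Recentering a chart shows that
$$r_\omega(y)\le C(m)\big(r_\omega(x)+d(x,y)\big). \tag{2.2}$$

When $R$ is bounded, the $W^{2,p}$ and Schauder estimates for (2.1) bound $g$ in $C^{1,1/2}$ on smaller balls. The same holds in any chart where $|g-I|$ is less than a small dimensional constant.

Condition (*iii*) implies $\mathrm{Vol}\,B(x,s)\ge cs^n$ for $s\le1$ [He, Lemma 2.2]. Thus the volume is bounded below and the diameter is bounded above.

### 2.2 Quoted results

We use Aubin and Yau's solution of the Monge–Ampère equation and basic Cheeger–Colding theory [CC]. We also use the following results, in which $\Psi$ depends only on $m$ and $\epsilon$ and tends to $0$ with $\epsilon$.

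**(A) Morse inequality** ([To, Theorem 1.1]; [WN] for projective $X$). If $A_1,A_2$ are nef classes, then
$$\mathrm{vol}(A_1-A_2)\ge A_1^m-mA_1^{m-1}\cdot A_2 .$$

**(B) Contact sets and comparison** ([DT], [BEGZ]). Let $\theta_0$ be a smooth closed form in a big class, and let $\psi\le0$ be $\theta_0$-psh.

* On $\{\psi=0\}$ we have $\theta_0\ge0$, and there the non-pluripolar measure $(\theta_0+dd^c\psi)^m$ equals $\theta_0^m$.
* If $\psi$ is the largest such function, then $\mathrm{vol}[\theta_0]=\int_{\{\psi=0\}}\theta_0^m$.
* If $\theta_0+dd^cf$ is a Kähler form, then $\int_{\{f<\psi\}}(\theta_0+dd^c\psi)^m\le\int_{\{f<\psi\}}(\theta_0+dd^cf)^m$.

**(C) Charts** ([LS, Theorem 1.4], with volume almost rigidity and the Cheng–Yau estimate). Let $\eta$ be a complete Kähler metric with $\mathrm{Ric}(\eta)\ge-\eta$. Suppose that $\ell\le\epsilon\le\epsilon(m)$ and $\mathrm{Vol}_\eta B_\eta(y,\ell)\ge(1-\epsilon)\lambda(B_\ell)$. Then there is a holomorphic chart centered at $y$, mapping a subset of $B_\eta(y,\ell)$ onto $B_\rho$ with $\rho=c(m,\epsilon)\ell$, in which
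$$\beta\le C(m)\eta,\qquad \mathrm{Vol}_\eta(B_\rho)\le C(m)\rho^n,\qquad \eta=dd^c\xi,\qquad \big|\xi-|z|^2\big|\le\Psi\rho^2 .$$

**(D) Stability and small perturbations** ([CP], [Sa]). Let $\xi$ be smooth and strictly psh on $\overline{B_1}$, with $|\xi-|z|^2|\le\epsilon\le\epsilon(m)$. Let $\hat\xi$ be the psh solution of $\det\hat\xi_{j\bar k}=1$ with the same boundary values. Then
$$\sup|\hat\xi-\xi|\le C\|\det\xi_{j\bar k}-1\|_{L^2}^{1/m}.$$
On $B_{1/2}$ we have $|dd^c\hat\xi-\beta|\le\Psi$ and $|D^3\hat\xi|\le C$.

**(E) Stratification** ([CJN]). Suppose that $\mathrm{Ric}(\eta)\ge-\eta$ and $\mathrm{Vol}_\eta B_\eta(x,1)\ge\nu$. Call a ball of radius $s$ *$\sigma$-split* if it is Gromov–Hausdorff $\sigma s$-close to the $s$-ball about a vertex of a cone $\mathbb R^{n-3}\times C(Z)$. Consider the points $y\in B_\eta(x,1)$ such that no ball $B_\eta(y,s)$ with $s_0\le s\le1$ is $\sigma$-split. They form a set of volume at most $C(m,\nu,\sigma)s_0^4$.

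**(F) Kähler splitting** ([CCT, Theorem 9.1], [LS, Appendix]). In a noncollapsed limit of Kähler manifolds with Ricci curvature bounded below, the maximal Euclidean factor of every tangent cone has even dimension.

### 2.3 A priori bound on the scalar curvature

**Proposition 2.1.** *If $\omega$ is extremal and $\underline R$ is the average of $R$, then*
$$\sup|R-\underline R|\le \frac{C(m)}{\mathrm{Vol}\,X}\int|R-\underline R|\,dV .$$

*Pf.* Let $f=\pm(R-\underline R)$. Its suitably normalized gradient flow $\Phi_s$ is holomorphic, and
$$\Phi_s^*\omega=\omega+dd^c\varphi_s,\qquad \varphi_s=\int_0^sf\circ\Phi_{s'}\,ds' .$$
This path has length $s\int|f|\,dV$ for the $L^1$ Finsler metric on Kähler potentials. By Darvas [Da], the associated distance satisfies $\int|\varphi|\,dV\le C(m)\,d_1(0,\varphi)$. Hence $\int|\varphi_s|\,dV\le C(m)\,s\int|f|\,dV$.

The function $f$ is Morse–Bott with even indices and coindices. So almost every flow line tends to its maximum set, and $\varphi_s/s\to\max f$ almost everywhere. Let $s\to\infty$. $\Box$

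### 2.4 The cohomological condition

Condition (*iv*) holds, after enlarging $\Lambda$, in each case of Corollary 1.3.

1. Take for $\alpha$ a fixed, sufficiently large Kähler class.
2. Take $\alpha=0$ or $\alpha=-K$, and note that $-K\cdot[\omega]^{m-1}=\frac1m\int R\,\omega^m$.
3. Take $\alpha=(m+1)[\omega]$ and use Mori's cone theorem.

Now let $(X,\omega)\in\mathcal M(m,\Lambda)$. Call a smooth closed real $(1,1)$-form $\theta$ *controlled* if $|\mathrm{tr}_\omega\theta|\le C(m,\Lambda)$ and $[\theta]$ is a combination of $\alpha$ and $K$ with coefficients in $[-2,2]$. The Ricci form is controlled. So is the harmonic representative of $\alpha$, which has constant trace. We denote it by $\alpha$ as well.

**Lemma 2.2.** *All intersection numbers of $[\omega]$, $\alpha$ and $K$ are bounded by $C(m,\Lambda)$. If $\theta$ is controlled, then $\int|\theta|^2\le C$. Moreover, for $t\le t_0(m,\Lambda)$ there is an $(\omega+t\theta)$-psh function $\psi[\theta]\le0$ with*
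$$\mathrm{Vol}\{\psi[\theta]\ne0\}\le Ct^2 .$$

*Pf.* The nef classes $\alpha$ and $\alpha+K$ have bounded degree against $[\omega]^{m-1}$, and $[\omega]^m\ge c$. By (A), the classes $C[\omega]-\alpha$ and $C[\omega]-(\alpha+K)$ are big. A product of these nef classes therefore does not decrease when we replace its factors by $C[\omega]$, one at a time. This proves the first claim.

The second claim follows from
$$|\theta|^2\omega^m=(\mathrm{tr}\,\theta)^2\omega^m-m(m-1)\,\theta^2\wedge\omega^{m-2}.$$

For the third, write $[\theta]=A_1-A_2$, where $A_1,A_2$ are bounded nonnegative combinations of $\alpha$ and $\alpha+K$. Applying (A) to $[\omega]+tA_1$ and $tA_2$ gives
$$\mathrm{vol}[\omega+t\theta]\ge\int_X(1+t\,\mathrm{tr}\,\theta)\,\omega^m-Ct^2>0 .$$
Let $\psi[\theta]$ be the largest nonpositive $(\omega+t\theta)$-psh function, and let $D$ be its zero set. By (B) and the arithmetic-geometric mean inequality,
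$$\mathrm{vol}[\omega+t\theta]\le\int_D\Big(1+\frac tm\mathrm{tr}\,\theta\Big)^m\omega^m\le\int_D(1+t\,\mathrm{tr}\,\theta)\,\omega^m+Ct^2 .$$
Comparing the two inequalities gives $\mathrm{Vol}(X\setminus D)\le Ct^2$. $\Box$

**Example 2.3.** Let $m\ge3$, and let $P_i$ be a finite $1/i$-dense subset of a flat complex torus. Arezzo and Pacard [AP] construct cscK metrics $\omega_i$ on the blow-up at $P_i$, with exceptional divisors of any sufficiently small size $\epsilon_i$.

If $\epsilon_i\to0$ fast enough, then $R\to0$, and Calabi's Chern–Weil formula gives $\int|\mathrm{Rm}|^2\to0$. Up to a uniform bi-Lipschitz constant, $\omega_i$ is obtained from the torus by replacing disjoint balls with scaled copies of one fixed compact piece. Hence (*iii*) holds uniformly: use the Sobolev–Poincaré inequality on the pieces, and extend functions across the deleted balls from the surrounding annuli.

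A chart contains no compact curve, so $r_\omega\le C\epsilon_i$ on the exceptional divisors. By (2.2), $\sup r_{\omega_i}\to0$. Thus both theorems fail without (*iv*), even with a bound on $\int|\mathrm{Rm}|^2$.

### 2.5 Open questions

Our argument leaves the following undecided.

**Problem 2.4.** Does Theorem 1.1 hold with $\delta=0$?

**Problem 2.5.** Does the complex structure extend over the singular set of $X_\infty$?

## 3 Analytic lemmas

This section is local. We begin with two lemmas of complex analysis.

**Lemma 3.1.** *Given $M$ and $p$, there are $\epsilon,C>0$ with the following property. If $P$ is psh on $B_1$, $\int P_+\,d\lambda\le M$ and $\lambda\{P<-M\}\le\epsilon$, then*
$$\sup_{B_{1/2}}P\le C,\qquad \int_{B_{1/2}}e^{-pP}d\lambda\le C .$$

*Pf.* The first bound is the mean value inequality. Any sequence of such functions with $\epsilon\to0$ subconverges in $L^1_{loc}$ to a psh function $P_\infty\ge-M$. By the Demailly–Kollár theorem [DK], $e^{-pP}\to e^{-pP_\infty}$ in $L^1_{loc}$. The second bound follows by contradiction. $\Box$

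**Lemma 3.2.** *Let $z$ be a holomorphic chart of a Kähler manifold $(X,\eta)$ onto a neighborhood of $\overline{B_\rho}$, with $\beta\le C(m)\eta$. Let $F:B_{5\sigma}\to X$ be holomorphic. Suppose that $F(0)\in\{|z|\le\rho/2\}$, and that $F(y_1)\notin\{|z|<\rho\}$ for some $|y_1|\le\sigma$. Then*
$$\sigma^{2-n}\int_{B_{5\sigma}}F^*\eta\wedge\beta^{m-1}\ge c(m)\rho^2 .$$

*Pf.* Let $f:\{|\zeta|\le2\}\to X$ be a holomorphic disc of area less than $e\rho^2$. Suppose that $f(\zeta_0)\in\{|z|\le3\rho/4\}$ for some $|\zeta_0|\le1$. Put
$$d=\min\big(|z-z(f(\zeta_0))|,\ \rho/5\big),$$
extended by $\rho/5$ to all of $X$. This function is $C$-Lipschitz. We claim that $d\circ f<\rho/5$ on $\{|\zeta|\le1\}$, if $e=e(m)$ is small.

By the length-area inequality there is a circle $|\zeta|=\tau\in(1,2)$ on which $d\circ f$ oscillates by less than $\rho/20$. So one of the numbers $\rho/20$, $3\rho/20$ differs by at least $\rho/40$ from all values of $d\circ f$ on this circle. If the claim fails, $d\circ f$ takes that value inside the circle. The curve then passes through the center of a $z$-ball of radius $\rho/40$ and has no boundary in that ball. By Lelong's inequality its area is at least $c\rho^2$. This proves the claim.

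For $y\in B_\sigma$ consider the discs $\zeta\mapsto F(\zeta y)$ and $\zeta\mapsto F(y_1+\zeta(y-y_1))$. If both had area less than $e\rho^2$, two applications of the claim would place $F(y_1)$ in $\{|z|<9\rho/10\}$. So the sum of their areas is at least $e\rho^2$.

Now average over $y$. For $y_*\in\{0,y_1\}$, the direction of the line through $y_*$ and $y$ has bounded density on $\mathbb P^{m-1}$. The mean area of the linear discs of radius $4\sigma$ centered at $y_*$ is
$$c(m)\,\sigma^{2-n}\int_{B(y_*,4\sigma)}F^*\eta\wedge\beta^{m-1}.$$
The lemma follows. $\Box$

The next proposition is the main local result. The interior estimate in [ChC] requires integrability of the metric and of its inverse to a high power depending on $m$. Here a power just above $1$ suffices, and the norm may be large.

For a potential $\varphi$ write $v=|z|^2-\varphi$, and put $\kappa=1/(4m+4)$.

**Proposition 3.3.** *For $N\ge N_0(m)$ there is $\delta_0(m,N,\Lambda)>0$ with the following property. Let $\omega=dd^c\varphi$ be a smooth Kähler metric on $\overline{B_1}$ that satisfies (iii) for compactly supported functions. Suppose that for some $\delta\le\delta_0$,*
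$$|R|\le\delta,\qquad\|G\|_{L^2(dV)}\le\delta,\qquad\|v\|_{L^2(dV)}\le\delta^\kappa, \tag{3.1}$$
$$\int e^{8N|G|}d\lambda+\int w^{11/10}dV\le\delta^{-N}. \tag{3.2}$$
*Then $|\omega(0)-\beta|\le C(m)\delta^\kappa$.*

*Pf.* It suffices to prove the following.

*Claim.* There are $\vartheta=\vartheta(m)$, a complex linear map $A$ with $|A-I|\le C(m)\delta^\kappa$, and a pluriharmonic polynomial $q$, such that $\vartheta^{-2}(\varphi-q)$ satisfies the hypotheses in the coordinates $Az/\vartheta$, with $\delta/2$ in place of $\delta$.

Indeed, when the Claim is iterated, the products of the maps $A$ converge to some $A_\infty=I+O(\delta^\kappa)$. The blow-ups of $\omega$ at $0$ converge weakly to $dd^c|A_\infty z|^2$. Since $\omega$ is smooth, this form is $\omega(0)$.

To prove the Claim we take any sequence of data with $\delta\to0$, and show that it holds along a subsequence. A quantity is called *negligible* if it is $O(\delta^k)$ for every $k$. The arithmetic-geometric mean inequality gives
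$$\Delta v=w-m\ge-G,\qquad\Delta_\beta v=m-\mathrm{tr}_\beta\omega\le-G. \tag{3.3}$$

*Step 1: an exceptional set.* By (3.1), (3.2) and Hölder's inequality,
$$\lambda\{|G|>1\}\le C\delta^{15/16},\qquad \int e^{4|G|}d\lambda\le C\delta^{-1/2}.$$
Hence $\int e^{2|G|}d\lambda\le C$. It follows that $\|f\|_{L^1(\lambda)}\le C\|f\|_{L^2(dV)}$ for every $f$, and that $e^G\to1$ in $L^1(\lambda)$. Interpolation gives $\|G\|_{L^{m+1}(\lambda)}\le C\delta^{2\kappa}$. The second inequality in (3.3) now yields
$$v\ge-C\delta^\kappa\quad\text{on }B_{0.9}.$$

Put $h=\delta^{\kappa/(n+2)}$. For $z_0\in B_{0.9}$, the function $h^{-2}(|z-z_0|^2-v)$ is psh, and its absolute value has bounded mean on $B(z_0,h)$. Skoda's uniform integrability theorem, summed over a cover by such balls, gives
$$\int_{B_{0.9}}e^{cv/h^2}d\lambda\le C .$$
So the set
$$E=B_{0.9}\cap\big(\{v>h\}\cup\{|G|>1/\delta\}\big)$$
has negligible Lebesgue measure. All moments of $v$ and $G$ on $B_{0.9}$ are bounded. By (3.2) and Hölder's inequality,
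$$\int_E(1+|v|+|G|)^2(1+w)\,dV\quad\text{is negligible.} \tag{3.4}$$
This is where we need an exponent greater than $1$ in (3.2).

*Step 2: a cutoff function.* Suppose that $f$ is the positive part of a smooth function whose Laplacian is at least $-k$. For every compactly supported Lipschitz function $\chi$, integration by parts gives
$$\int|\nabla(\chi f)|^2dV\le\int\big(f^2|\nabla\chi|^2+\chi^2fk\big)dV. \tag{3.5}$$
A fixed smooth function $\chi(z)$ satisfies $|\nabla\chi|^2+|\Delta\chi|\le Cw$. By (3.3)–(3.5), the functions $(v-h)_+$ and $(\pm G-1/\delta)_+$ therefore have negligible energy on $B_{0.8}$.

Let $T(s)=\min(1,(2-s)_+)$, and set
$$\zeta=T(v/h)\,T(\delta|G|).$$
On $B_{0.8}$ the function $\zeta$ has negligible energy and equals $1$ outside $E$. On its support we have $|v|\le2h$ and $|G|\le2/\delta$.

*Step 3: weighted estimates.* We have
$$\Delta e^{v/h}=e^{v/h}\big(h^{-1}(w-m)+h^{-2}|\nabla v|^2\big).$$
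Multiply by $u^2$, integrate by parts and use Cauchy–Schwarz. This gives $\int u^2(w-m)e^{v/h}dV\le h\int|\nabla u|^2e^{v/h}dV$. So for $u$ compactly supported in $\{|v|\le2h\}$,
$$\int u^2w\,dV\le Ch\int|\nabla u|^2dV+C\int u^2dV. \tag{3.6}$$

Put $\bar G=G/\delta$ and $\bar v=v/\delta^\kappa$. Let $f$ be one of $1,\ \bar G_+,\ \bar G_-,\ \bar v_+$. Then (3.5) holds with $f$ and $k$ bounded in $L^2(dV)$.

Fix $J=J(m,N)$ with $h^{J-1}\le\delta^{N+2}$. Choose cutoffs $\chi_0,\dots,\chi_J$ supported in $B_{0.8}$, with $\chi_0=1$ on $B_{0.7}$ and $\chi_{j+1}=1$ on $\mathrm{supp}\,\chi_j$. Let $I_j=\int(\chi_j\zeta f)^2w\,dV$. By (3.5) and (3.6),
$$\int|\nabla(\chi_j\zeta f)|^2dV\le CI_{j+1}+C,\qquad I_j\le ChI_{j+1}+C .$$
Since $I_J\le C\delta^{-N-2}$, we get $I_1\le C$. Hence $\chi_0\zeta f$ has bounded energy, and by (*iii*) it is bounded in $L^{2n/(n-2)}(dV)$. Together with (3.4) and $\bar v\ge-C$, this shows that
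$$\int_{B_{0.7}}\Big((1+\bar G^2+\bar v^2)\,w+\zeta^2|\nabla\bar G|^2\Big)dV\le C. \tag{3.7}$$
It also shows that $\bar G^2$ and $\bar v^2$ are uniformly integrable for $dV$ on $B_{0.7}$.

*Step 4: the operator tends to $\Delta_\beta$.* Let $\chi\ge0$ be a fixed cutoff in $B_{0.7}$. By (3.4) and (3.7),
$$\int\chi(w-m+G)\,dV=\int(v\Delta\chi+\chi G)\,dV\to0 .$$
Here $w-m+G=\sum(l_j-1-\log l_j)\ge0$, where the $l_j$ are the eigenvalues of $g^{-1}$. So on $B_{0.6}$ we have $g\to I$ in measure and $we^G\to m$ in $L^1(\lambda)$.

The function
$$\frac{|e^Gg^{-1}-I|^2}{(1+w)e^G}\le C(we^G+e^{-G})$$
is therefore uniformly integrable and tends to $0$ in measure. By (3.7) and Cauchy–Schwarz,
$$\int f\,\Delta\chi\,dV-\int f\,\Delta_\beta\chi\,d\lambda\to0 \tag{3.8}$$
for $f\in\{\bar G,\bar v\}$ and $\chi\in C_c^\infty(B_{0.6})$.

*Step 5: harmonic limits.* The functions $\bar v$ are precompact in $L^1_{loc}$, by the second inequality in (3.3).

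For $\bar G$, let $S$ be any compactly supported Lipschitz function on $\mathbb R$. The function $u=\zeta S(\bar G)$ has bounded energy on $B_{0.7}$ and is supported where $|G|\le1$. Also $\int_{B_{0.7}}\mathrm{tr}_\beta\omega\,d\lambda\le C$, because $\varphi$ is psh and bounded in $L^1$. Thus on $B_{0.7}$,
$$\int|du|_\beta\,d\lambda\le C\Big(\int|\nabla u|^2dV\Big)^{1/2}\Big(\int\mathrm{tr}_\beta\omega\,d\lambda\Big)^{1/2}\le C .$$
Since $\bar G$ is bounded in $L^1(\lambda)$, it follows that $\bar G$ is precompact in measure.

Pass to limits $\bar G_\infty$ and $\bar v_\infty$ on $B_{0.6}$. Their $L^2(\lambda)$ norms are at most $1$. By uniform integrability, $\bar G-\bar G_\infty$ and $\bar v-\bar v_\infty$ tend to $0$ in $L^1(\lambda)$.

Equation (3.8) and $\Delta\bar G=-R/\delta$ give $|\Delta_\beta\bar G_\infty|\le1$. So $\bar G_\infty$ is bounded in $C^1(B_{1/2})$ by $C(m)$. Since $G/\delta^\kappa\to0$, (3.3) and (3.8) show that $\bar v_\infty$ is both subharmonic and superharmonic. So it is harmonic, and bounded in $C^3(B_{1/2})$ by $C(m)$. Using uniform integrability again, both differences tend to $0$ in $L^2(B_{1/2},dV)$.

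*Step 6: rescaling.* Let $Y$ be the second order Taylor polynomial of $\bar v_\infty$ at $0$. Write
$$|z|^2-\delta^\kappa Y=|Az|^2+q,$$
with $q$ pluriharmonic and $|A-I|\le C(m)\delta^\kappa$. Since $Y$ is harmonic, $\log|\det A|^2=O(\delta^{2\kappa})$. After multiplying $A$ by a scalar $1+O(\delta^{2\kappa})$, we may assume that $\log|\det A|^2=\delta\bar G_\infty(0)$.

For the new potential and coordinates,
$$G'=G-\delta\bar G_\infty(0),\qquad v'=\vartheta^{-2}\big(v-\delta^\kappa Y+O(\delta^{2\kappa})\big),\qquad R'=\vartheta^2R .$$
By Step 5, on the new unit ball,
$$\|G'\|_{L^2(dV')}\le(C(m)\vartheta+o(1))\,\delta,\qquad\|v'\|_{L^2(dV')}\le(C(m)\vartheta+o(1))\,\delta^\kappa .$$
Fix $\vartheta\le1/4$ with $C(m)\vartheta\le1/4$. Then (3.1) holds with $\delta/2$.

The left side of (3.2) grows by a factor of at most $4\vartheta^{-n}$. So (3.2) holds with $\delta/2$ if $2^{N_0}\ge4\vartheta^{-n}$. The Sobolev inequality persists when the metric is enlarged by a constant factor. This proves the Claim. $\Box$

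## 4 Regularity of the metric

From now on $(X,\omega)\in\mathcal M(m,\Lambda)$.

### 4.1 A comparison metric with Ricci curvature bounded below

**Proposition 4.1.** *For $t\le t_0(m,\Lambda)$ there are Kähler forms $\omega'$ and $\eta$, a controlled form $\theta$, a smooth function $U\ge0$ and a positive measure $\mu$ with $\mu(X)\le Ct^2|\log t|$, such that the following hold.*

*(a) $\eta=\omega+t\theta-t\,dd^cU$ and $t\,\mathrm{Ric}(\eta)=\omega'-\eta$.*

*(b) Every wedge product $\Theta$ of $m$ forms taken from $\{\omega,\omega',\eta\}$ satisfies $|\Theta-\omega^m|\le Ct\,\omega^m+\mu$.*

*(c) Outside a set $Z$ with $\mathbf 1_Z\,\omega^m\le\mu$, we have $U\le1$ and $\psi[\pm\mathrm{Ric}(\omega)]=\psi[-\theta]=0$.*

*Pf.* Solve $b-t\Delta b=t\,\mathrm{tr}_\omega(\alpha-\mathrm{Ric}(\omega))$. The maximum principle gives $|b|\le Ct$. The form
$$\theta=\alpha-\mathrm{Ric}(\omega)+dd^cb$$
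satisfies $t\,\mathrm{tr}_\omega\theta=b$, so it is controlled. Put
$$\psi_1=\tfrac12\psi[2\alpha],\qquad\psi_0=\psi_1+\tfrac12\psi[2\theta-2\alpha].$$
Then $\psi_1$ is $(\omega+t\alpha)$-psh, $\psi_0$ is $(\omega+t\theta)$-psh, and $\psi_0\le\psi_1\le0$. By Lemma 2.2, the set $D=\{\psi_0=0\}$ satisfies $\mathrm{Vol}(X\setminus D)\le Ct^2$.

*The form $\omega'$.* We approximate an envelope as in Berman [Be]. Let $b'$ be the constant $t\,\mathrm{tr}_\omega\alpha$. The class $[\omega]+t\alpha$ is Kähler, so for every $k>0$ we can solve
$$\omega'=\omega+t\alpha+dd^c\psi',\qquad\omega'^m=e^{k\psi'+b'}\omega^m .$$
At a maximum of $\psi'$ we have $\omega'^m\le(1+b'/m)^m\omega^m$. Hence $\psi'\le0$. Integrating the equation gives
$$\int(1-e^{k\psi'})\,\omega^m\le Ct^2. \tag{4.1}$$

By regularization [BK], there is a smooth strictly $(\omega+t\alpha)$-psh function $f$ with $\psi_1-t^3\le f<0$. For large $k$ it is a subsolution of the equation. Fix such a $k$. Then
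$$\psi_0-t^3\le\psi'\le0. \tag{4.2}$$

*The form $\eta$.* The class $[\omega]+t(\alpha+K)$ is Kähler, so we can solve
$$\eta=\omega+t\theta-t\,dd^cU,\qquad\eta^m=e^{b-U-\psi'/t}\,\omega^m .$$
Applying $-dd^c\log$ to the second equation gives (a). Since $\psi'\le0$,
$$m+b-t\Delta U=\mathrm{tr}_\omega\eta\ge me^{(b-U)/m}\ge m+b-U .$$
So $t\Delta U\le U$, and therefore $U\ge0$.

Next we show that $U$ is small on most of $X$. For $0<s\le1$ let $Z_s=\{-tU<\psi_0-ts\}$. On $Z_s$, (4.2) gives $\eta^m\le e^{b-s+t^2}\omega^m$. On $D$ the form $\omega+t\theta$ is nonnegative with bounded trace, so there
$$(\omega+t\theta)^m\ge\big(e^b-Ct^2(1+|\theta|^2)\big)\omega^m .$$
By (B), $\int_{Z_s\cap D}(\omega+t\theta)^m\le\int_{Z_s}\eta^m$. With Lemma 2.2 this yields
$$(1-e^{-s})\int_{Z_s}e^b\omega^m\le Ct^2 .$$
Since $\{U>s\}\cap D\subset Z_s$, we get $\mathrm{Vol}\{U>s\}\le Ct^2/s$. Hence
$$\int\min(U,1)\,\omega^m\le Ct^2|\log t|. \tag{4.3}$$

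*The measure.* Attach the functions $0,b',b$ to $\omega,\omega',\eta$ respectively. For a product $\Theta$, let $b_\Theta$ be the mean of the functions attached to its $m$ factors. By Lemma 2.2,
$$\int\Theta=\int e^{b_\Theta}\omega^m+O(t^2).$$
The mixed determinant inequality gives
$$\Theta\ge e^{b_\Theta}\min\big(e^{k\psi'},e^{-U}\big)\,\omega^m .$$
By (4.1) and (4.3), the negative part of $\Theta-e^{b_\Theta}\omega^m$ has mass at most $Ct^2|\log t|$. Its total integral is $O(t^2)$, so the positive part obeys the same bound.

Let $Z$ be the set where one of the conditions in (c) fails. Its volume is at most $Ct^2$. Take
$$\mu=\mathbf 1_Z\,\omega^m+\sum_\Theta\big|\Theta-e^{b_\Theta}\omega^m\big| .\qquad\Box$$

Fix $a\in(0,\frac12]$ and put $t=r^2$. We now *work at scale $r$*. This means that we divide $\omega,\omega',\eta$ and the functions $\psi[\cdot]$ by $t$, and $\mu$ by $t^m$, keeping the same names. Then
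$$\eta=\omega+\theta-dd^cU,\qquad\mathrm{Ric}(\eta)=\omega'-\eta\ge-\eta,\qquad|R|\le\Lambda r^2, \tag{4.4}$$
and (*iii*) still holds. Write $\tilde r=r_\omega/r$. Call a point $x$ *good* if
$$\mu(B_\eta(x,10))\le r^a\,\mathrm{Vol}_\eta B_\eta(x,1).$$

**Lemma 4.2.** *Let $r$ be small. Before rescaling, the points that are not good have $\omega$-volume at most $Cr^{4-a}|\log r|$. If $x$ is good, then $\mathrm{Vol}_\eta B_\eta(x,1)\ge c(m,\Lambda)$, and on $B=B_\eta(x,10)$ we have*
$$\mu(B)+\int_B|\Theta-\eta^m|\le Cr^a, \tag{4.5}$$
$$\int_B\big(|\omega-\eta|_\eta+|\mathrm{Ric}(\eta)|_\eta\big)\eta^m+\int_B|\omega-\eta|_\omega\,\omega^m\le Cr^{a/2}. \tag{4.6}$$

*Pf.* By Proposition 4.1(b), $|\Theta-\eta^m|\le C(r^2\eta^m+\mu)$. Take a maximal disjoint family of balls $B_\eta(x_j,10)$ whose centers are not good. The doubled balls cover all such points. By Bishop–Gromov, their total volume is at most $Cr^{-a}\mu(X)$. This gives the first claim.

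Let $x$ be good, and put $V=\mathrm{Vol}_\eta B_\eta(x,1)$. Then (4.5) holds with $Cr^aV$ on the right, and $V\le C$. Apply (*iii*) to an $\eta$-Lipschitz cutoff that equals $1$ on $B_\eta(x,1)$ and is supported in $B_\eta(x,2)$. Its $\omega$-energy is at most $C\int_B\eta\wedge\omega^{m-1}\le CV$. So $V^{(n-2)/n}\le CV$, which bounds $V$ from below.

Positive numbers $l_1,\dots,l_m$ satisfy
$$\sum|l_j-1|\le C(e+\sqrt e),\qquad e=\Big|\sum l_j-m\Big|+\Big|\prod l_j-1\Big| .$$
Apply this to the relative eigenvalues of the pairs $(\omega,\eta)$, $(\omega',\eta)$ and $(\eta,\omega)$. Then (4.5) gives (4.6). $\Box$

### 4.2 The $\epsilon$-regularity theorem

Define, for the unscaled metric,
$$Q=\sup_{0<s\le1}s^{-3}\,\mathrm{Vol}(\Sigma_s).$$
This is finite because $\omega$ is smooth. We call the scale $r$ *admissible* if $Q\le r^{-4}$.

**Theorem 4.3.** *There are $\epsilon_0,c_0>0$, depending only on $m$, with the following property. Let $\ell_0>0$, and let $r\le r_0(m,\Lambda,a,\ell_0)$ be admissible. Suppose that $x$ is good, $y\in B_\eta(x,2)$, $\ell_0\le\ell\le\epsilon_0$, and*
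$$\mathrm{Vol}_\eta B_\eta(y,\ell)\ge(1-\epsilon_0)\lambda(B_\ell).$$
*Then $\tilde r\ge c_0\ell$ and $c_0\,\omega\le\eta$ on $B_\eta(y,c_0\ell)$.*

*Pf.* Take the chart $B_\rho$ and the potential $\xi$ given by (C). We shall shrink $B_\rho$ by a fixed factor a bounded number of times, without changing its name. Constants $C$ may depend on $m,\Lambda,a,\ell_0$. The positive exponents $c$ in $r^c$ depend only on $m$ and $a$.

*Step 1: potentials.* Put $H=\log(\eta^m/\beta^m)$. By (C), $H\ge-C(m)$ and the mean of $e^H$ is at most $C(m)$. By (4.4), $dd^cH=\eta-\omega'$. Since $\beta\le C\eta$, (4.6) shows that $\omega-\eta$ and $dd^cH$ have Euclidean $L^1$ norm at most $Cr^{a/2}$.

A closed real $(1,1)$-form on a ball has a potential on the half ball whose $L^1$ norm is bounded by a constant times that of the form. To see this, subtract $dd^c$ of the Newtonian potential of the trace. What remains has harmonic coefficients, and the Poincaré lemma applies to it with bounds.

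So there are a potential $\varphi$ for $\omega$ and a pluriharmonic function $H_0$ with
$$\|\varphi-\xi\|_{L^1}+\|H-H_0\|_{L^1}\le Cr^{a/2}. \tag{4.7}$$
After shrinking, $|H_0|+\rho|DH_0|\le C(m)$. By (4.5) and $H\ge-C$,
$$\|e^G-e^H\|_{L^1}\le Cr^a,\qquad\lambda\{|G-H|>r^{a/2}\}\le Cr^{a/2},\qquad\lambda(Z\cap B_\rho)\le Cr^a. \tag{4.8}$$

*Step 2: exponential integrability.* The following five functions are psh:
$$\varphi,\qquad\xi-H,\qquad P_\pm=\varphi\pm G+\psi[\mp\mathrm{Ric}(\omega)],\qquad P_0=2\varphi-\xi-U+\psi[-\theta].$$
By (4.7) and (4.8), each is at least $-C$ outside a set whose measure tends to $0$ with $r$. We apply Lemma 3.1 to them in turn.

* The first two have positive parts bounded in $L^1$. In particular we get $\varphi\le C$.
* Next, $P_+\le C+G$ and $\int e^Gd\lambda\le C$. So the lemma applies to $P_+$, and $-G\le C-P_+$.
* Then $P_-\le C-G\le C-P_+$. So the lemma applies to $P_-$, and $G\le C-P_-$.
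* Finally $P_0\le C-U\le C$. So the lemma applies to $P_0$, and $U\le C-P_0$.

Thus for each $p$, once $r$ is small enough,
$$\int_{B_\rho}\big(e^{p|\varphi|}+e^{p|H|}+e^{p|G|}+e^{pU}\big)d\lambda\le C_p. \tag{4.9}$$
Only finitely many values of $p$ will be used.

*Step 3: a smooth model.* By (4.7) and (4.9), $\|e^H-e^{H_0}\|_{L^2}\le r^c$. For a test function $\chi$,
$$\Big|\int\chi(\eta^m-\beta^m)\Big|=\Big|\int(\xi-|z|^2)\,dd^c\chi\wedge\sum_j\eta^j\wedge\beta^{m-1-j}\Big|\le\Psi\rho^{n+2}\sup|D^2\chi| .$$
Since $\rho|DH_0|\le C(m)$, it follows that $|H_0|\le\Psi$ after shrinking.

Write $H_0=\mathrm{Re}\,f$, with $f$ holomorphic and $f(0)$ real. Replace $z_1$ by $\int_0^{z_1}e^{f/2}dz_1$. This change of coordinates is $\Psi$-close to the identity at scale $\rho$. It preserves all the estimates above and reduces us to $H_0=0$.

Let $\hat\xi$ be given by (D). After shrinking,
$$\det\hat\xi_{j\bar k}=1,\qquad|dd^c\hat\xi-\beta|\le\Psi,\qquad|D^3\hat\xi|\le C .$$
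By (D), (4.7), (4.8) and interpolation with (4.9),
$$\|\varphi-\hat\xi\|_{L^2(dV)}+\|G\|_{L^2(dV)}+\|e^G-1\|_{L^1(\lambda)}\le r^{c}. \tag{4.10}$$

*Step 4: the inverse metric.* We claim that
$$w\le C\min(\tilde r,1)^{-5/2}\quad\text{on }B_{\rho/2}. \tag{4.11}$$
Let $q\in B_{\rho/2}$ and $s=\frac12\min(\tilde r(q),1)$. Let $F:B_s\to X$ be a regular chart for $\omega$ at $q$. Let $\sigma\le s/20$ be maximal with $F(B_\sigma)\subset\{|z|<\rho\}$. Cauchy's estimate for $z\circ F$ gives $w(q)\le C\sigma^{-2}$. So it suffices to show that $\sigma\ge s^{5/4}/C$, and we may assume that $\sigma<s/20$.

By Lemma 3.2 and Lelong's monotonicity formula,
$$\int_{F(B_\tau)}\mathrm{tr}_\omega\eta\,dV\ge c(m)\rho^2\tau^{n-2},\qquad5\sigma\le\tau\le s/2 .$$
By (4.4), $-\Delta U\ge\mathrm{tr}_\omega\eta-C$. Also $U\ge0$ on all of $X$, including the part of $F(B_s)$ that lies outside the $z$-chart.

On $B_s$ the Laplacian of $F^*\omega$ is uniformly elliptic. Its Dirichlet Green function is at least $c(m)|y'-y''|^{2-n}$ for $y',y''\in B_{s/2}$. Hence on $F(B_\sigma)$,
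$$U\ge c(m)\rho^2\int_{5\sigma}^{s/2}\frac{\tau^{n-2}\,d\tau}{(\sigma+\tau)^{n-1}}-C\ge c'(m)\rho^2\log\frac s\sigma-C .$$
Choose $p$ with $p\,c'(m)\rho^2\ge5n$. By (4.9), $\int_{B_\rho}e^{pU}dV\le C$. Therefore $\sigma^n(s/\sigma)^{5n}\le C$, which proves (4.11).

Since $r$ is admissible, at scale $r$ we have
$$\mathrm{Vol}\{\tilde r<s\}\le r^{-n}Q\,(rs)^3\le r^{-n-1}s^3,\qquad s\le1 .$$
As $\frac52\cdot\frac{11}{10}<3$, (4.11) gives
$$\int_{B_{\rho/2}}w^{11/10}dV\le Cr^{-n-1}. \tag{4.12}$$

*Step 5: conclusion.* Let $z_0\in B_{\rho/4}$. Put $\delta=r^{c/(n+3)}$, with $c$ as in (4.10). Choose $A$ near $I$ with $dd^c|Az|^2=dd^c\hat\xi(z_0)$, so that $|\det A|=1$.

Use the coordinates $A(z-z_0)/\delta$ and the metric $\delta^{-2}\omega$. As potential take $\delta^{-2}(\varphi-q_0)$, where $q_0$ is the pluriharmonic part of the second order Taylor polynomial of $\hat\xi$ at $z_0$. By (4.10) and Taylor's formula, on the new unit ball,
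$$|R|\le\delta,\qquad\|G\|_{L^2(dV)}\le\delta,\qquad\|v\|_{L^2(dV)}\le C\delta\le\delta^\kappa .$$
By (4.9) and (4.12), the left side of (3.2) is at most $\delta^{-n}(C_{8N}+Cr^{-n-1})$. This is less than $\delta^{-N}$ for a suitable $N=N(m,a)$ and small $r$. Proposition 3.3 gives
$$|\omega-dd^c\hat\xi|(z_0)\le C\delta^\kappa .$$

Thus $|\omega-\beta|\le\Psi$ on $B_{\rho/4}$. If $\epsilon_0$ is small, the elliptic estimates of §2.1 give $|Dg|\le C(m)/\rho$ on $B_{\rho/8}$. Since $\beta\le C(m)\eta$, the theorem follows. $\Box$

## 5 Weak compactness

We first record two ways of comparing distances. Consider a sequence of noncollapsed $\eta$-balls on which the integrals in (4.6) tend to $0$.

**(D1)** On concentric smaller balls, $d_\omega(p,q)\le d_\eta(p,q)+o(1)$ outside a set of pairs of measure $o(1)$. This is the segment inequality [CC], applied to $|\omega-\eta|_\eta$.

**(D2)** Let $f$ be uniformly bounded, $1$-Lipschitz for $\eta$, and constant outside the given ball. Then $\int(|df|_\omega-1)_+\,dV\to0$. So in regular charts for $\omega$ of fixed radius, $f$ subconverges in $L^1$ to a function that is $1$-Lipschitz for the limit metric.

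The first lemma excludes singularities of codimension two. Its proof adapts the slicing argument of [CCT].

**Lemma 5.1.** *There is $C_1=C_1(m,\Lambda,a)$ with the following property. For every $\tau\in(0,1)$ there is $r_0$ such that, if $r\le r_0$ is admissible and $x$ is good, then*
$$\mathrm{Vol}_\eta\big(B_\eta(x,1)\cap\{\tilde r<\tau\}\big)\le C_1\tau^4 .$$

*Pf.* We claim that there is $\sigma\in(0,\epsilon_0]$ with the following property. Let $s_0>0$, let $r\le r_0(s_0)$ be admissible, and let $x$ be good. If $y\in B_\eta(x,1)$, $s_0\le s\le1$ and $B_\eta(y,s)$ is $\sigma$-split, then
$$\mathrm{Vol}_\eta B_\eta(y,\sigma s)\ge(1-\epsilon_0)\lambda(B_{\sigma s}).$$
Granting this, Theorem 4.3 gives $\tilde r(y)\ge c_0\sigma s_0$. The lemma then follows from (E) and Lemma 4.2, with $s_0=\tau/(c_0\sigma)$. If this number exceeds $1$, the lemma is trivial.

Suppose that the claim fails for $\sigma_i=1/i$ and some numbers $s_{0,i}$. Choose counterexamples with $r_i$ so small that $r_i^{a/2}s_{0,i}^{-n}\to0$, and that Theorem 4.3 applies with $\ell_0=s_{0,i}/i$. Rescale so that $s_i=1$. The integrals in (4.6) still tend to $0$.

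By (F), the balls $B_\eta(y_i,1)$ subconverge to the unit ball of $\mathbb R^{n-2}\times\mathbb C_\gamma$. Here $\mathbb C_\gamma$ is the flat cone of angle $2\pi\gamma$, with $0<\gamma\le1$. If $\gamma=1$, volume convergence and Bishop–Gromov give a contradiction. So $\gamma<1$.

*Convergence off the axis.* Near each point off the axis, Theorem 4.3 gives regular charts of definite size for $\omega_i$, and $\omega_i\le C\eta_i$. A small $\eta_i$-ball there has definite volume and lies in a comparably small $\omega_i$-ball. So (D1), and (D2) applied to truncated distance functions, show that $d_{\omega_i}-d_{\eta_i}\to0$ uniformly near such a point.

By the $C^{1,1/2}$ bounds, the metrics $\omega_i$ converge in the $C^1$ Cheeger–Gromov sense to the flat metric off the axis. The complex structures converge to a parallel one.

On this region $u_i=\log(\omega_i^m/\eta_i^m)$ is bounded above, so (4.5) gives $u_i\to0$ in $L^1_{loc}$. Also
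$$\Delta u_i=\mathrm{tr}_{\omega_i}\mathrm{Ric}(\eta_i)-R\to0\quad\text{in }L^1_{loc},$$
by (4.6) and $\omega_i\le C\eta_i$. Hence $u_i\to0$ in $W^{1,1}_{loc}$.

*Holonomy.* Write a point of the limit as $(e,\zeta)\in\mathbb R^{n-2}\times\mathbb C_\gamma$, and let $|\zeta|$ be the distance to the axis. Choose smooth, uniformly $\eta_i$-Lipschitz maps $(e_i,d_i)$ that converge to $(e,|\zeta|)$. By patching, we may assume that they agree with $(e,|\zeta|)$, under the Cheeger–Gromov embeddings, near $\{|e|\le\frac14,\ \frac18\le|\zeta|\le\frac14\}$.

For almost every $(e,s)$ with $|e|<\frac14$ and $\frac18<s<\frac14$, the set
$$S=\{e_i=e,\ d_i\le s\}$$
is a compact oriented surface. Its boundary is the circle $\{e\}\times\{|\zeta|=s\}$. By the coarea formula we can choose $(e,s)$, depending on $i$, so that
$$\int_S\mathrm{Ric}(\eta_i)\to0,\qquad\int_{\partial S}|du_i|\to0 .$$

The first limit says that the $\eta_i$-holonomy of the canonical bundle around $\partial S$ tends to $1$. By the second, so does the $\omega_i$-holonomy.

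On the other hand, the limit holonomy of the tangent bundle is a rotation through $2\pi\gamma$ in one plane. It commutes with the complex structure, so this plane is a complex line. Its complex determinant is therefore $e^{\pm2\pi\sqrt{-1}\gamma}\ne1$. This is a contradiction. $\Box$

The second lemma lets us count the good balls that contain a point of small regularity scale.

**Lemma 5.2.** *There is $c_1=c_1(m,\Lambda,a)>0$ with the following property. If $r\le c_1$ is admissible, $x$ is good and $\tilde r(x)<c_1$, then*
$$\mathrm{Vol}_\eta\big(B_\eta(x,1)\cap\{\tilde r<1\}\big)\ge c_1 .$$

*Pf.* Otherwise there is a sequence along which $r$, $\tilde r(x)$ and this volume all tend to $0$. Fix dimensional constants $0<s'\ll s\ll\epsilon_0$.

By (D1) there is a point $p\in B_\eta(x,s')$ with $\tilde r(p)\ge1$, such that $B_\omega(p,3s')$ contains $B_\eta(x,s')$ up to a set of measure $o(1)$.

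Apply (D2) to $f=\min(d_\eta(x,\cdot),1)$ in a regular chart at $p$. The limit is $1$-Lipschitz, and it is at most $s'$ somewhere within distance $3s'$ of $p$. So it is at most $s+4s'$ on the $s$-ball about $p$. Using (4.5), we get
$$\mathrm{Vol}_\eta B_\eta(x,s+5s')\ge\mathrm{Vol}_\omega B_\omega(p,s)-o(1)\ge(1-C(m)s)\lambda(B_s)-o(1).$$
For suitable $s$ and $s'$, Theorem 4.3 applies with $y=x$ and $\ell=s+5s'$. It gives $\tilde r(x)\ge c_0s$, a contradiction. $\Box$

**Theorem 5.3.** *For $a\in(0,\frac12]$ and $r\le1$, every member of $\mathcal M(m,\Lambda)$ satisfies*
$$\mathrm{Vol}(\Sigma_r)\le C(m,\Lambda,a)\,r^{4-2a}.$$

*Pf.* Let $\tau<c_1$, and let $r\le r_0(\tau)$ be admissible. Work at scale $r$. Let $E$ be the set of good points with $\tilde r<\tau$. Choose a maximal subset $\{x_j\}\subset E$ with mutual $\eta$-distances at least $1$.

The balls $B_\eta(x_j,1)$ cover $E$ and have bounded overlap. By Lemma 5.2, their number is at most $C\,\mathrm{Vol}_\eta\{\tilde r<1\}$. By Lemma 5.1,
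$$\mathrm{Vol}_\eta(E)\le C\tau^4\,\mathrm{Vol}_\eta\{\tilde r<1\}.$$
Convert to $\omega$-volumes by Proposition 4.1(b), add the points that are not good, and undo the scaling. This gives
$$\mathrm{Vol}(\Sigma_{\tau r})\le C_2\,\tau^4\,\mathrm{Vol}(\Sigma_r)+C_2\,r^{4-a}|\log r| ,$$
where $C_2$ does not depend on $\tau$ or $Q$.

Fix $\tau$ with $C_2\tau^{2a}\le\frac12$. The function $W(r)=r^{2a-4}\,\mathrm{Vol}(\Sigma_r)$ then satisfies
$$W(\tau r)\le\tfrac12W(r)+C\qquad\text{for }r\le r_1:=\min(r_0,Q^{-1/4}).$$
For $r\ge\tau r_1$, (*ii*) gives $W(r)\le Cr_1^{2a-4}$. By iteration,
$$\sup_{r\le1}W(r)\le Cr_1^{2a-4}\le C\big(1+Q^{(4-2a)/4}\big). \tag{5.1}$$

For $a=\frac12$ the left side of (5.1) is $Q$. So $Q\le C(1+Q^{3/4})$. Since $Q$ is finite, $Q\le C(m,\Lambda)$. Inserting this bound in (5.1) proves the theorem for every $a$. $\Box$

This is Theorem 1.1.

**Theorem 5.4** (Compactness). *Every sequence in $\mathcal M(m,\Lambda)$ has a subsequence that converges in the Gromov–Hausdorff topology to a compact space $X_\infty=\mathcal R\sqcup\mathcal S$ with the following properties.*

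1. *$\mathcal S$ is closed and has upper Minkowski dimension at most $n-4$.*
2. *$\mathcal R$ is dense. It is a complex manifold with a $C^1$ Kähler metric, which locally induces the distance of $X_\infty$.*
3. *On $\mathcal R$ the metrics and complex structures converge in the $C^1$ Cheeger–Gromov sense, and $\mathrm{Vol}\,\mathcal R=\lim\mathrm{Vol}\,X_i$.*
4. *If the $\omega_i$ are extremal, then the convergence on $\mathcal R$ is smooth and the limit is extremal.*

*Pf.* The lower bound on the volume of balls, together with (*ii*), gives Gromov–Hausdorff precompactness.

The functions $x\mapsto\inf_y\big(r_{\omega_i}(y)+d(x,y)\big)$ are $1$-Lipschitz. By (2.2) they are uniformly comparable to $r_{\omega_i}$. Pass to a uniform limit of these functions, and let $\mathcal S$ be its zero set.

A ball of radius $s$ centered on $\mathcal S$ is a limit of balls contained in $\Sigma_{Cs}$, each of volume at least $cs^n$. By Theorem 5.3, a disjoint family of such balls has at most $C_as^{4-2a-n}$ members. This proves (1).

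Near a point of $\mathcal R$ there are regular charts of fixed radius, in which the metrics are bounded in $C^{1,1/2}$. Their transition maps are holomorphic and bounded. A diagonal subsequence gives the Kähler structure on $\mathcal R$ and the convergence.

Theorem 5.3 shows that $\mathrm{Vol}(\Sigma_s)\to0$ uniformly as $s\to0$. So no volume is lost, and $\mathcal S$ contains no ball. This proves (2) and (3).

Now let the metrics be extremal. In each chart the functions $V^j=g^{j\bar k}\partial_{\bar k}R$ are holomorphic. They are bounded as distributions, because $R$ is bounded and $g$ is bounded in $C^1$. So they are bounded in every $C^k$ norm on smaller balls.

Suppose that $g$ is bounded in $C^{k,1/2}$. The equation $\partial_{\bar k}R=g_{j\bar k}V^j$ then bounds $R$ in $C^{k+1,1/2}$. The Schauder estimates for (2.1) bound $g$ in $C^{k+1,1/2}$. By induction the convergence is smooth, and the extremal equation passes to the limit. $\Box$

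Theorem 1.2 follows from Theorem 5.4 and Proposition 2.1. Corollary 1.3 then follows from §2.4.
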